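# The capacity of the DNA storage channel

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the capacity of the noisy shuffling-sampling (DNA storage) channel for every discrete memoryless read channel, every sampling distribution with finite mean, and every logarithmic strand length. The formula is single-letter, and the strong converse holds. Previous results required low noise, or a binary symmetric channel with exactly one read per strand.

At high noise the capacity differs from the known low-noise formula. In particular, it is zero whenever one read carries less information than a strand index, however large the coverage depth. This disproves a published achievability bound in that regime.

The theorem extends to correlated reads, which covers synthesis noise. We deduce capacity formulas for reads with insertions and deletions, for noisy torn paper with lost and repeated fragments, and for noisy shotgun sequencing.

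## 1. The problem and previous results

Weinberger and Shomorony [1] study when shuffled random fragments can be reordered against a noisy reference. The coding problem behind that work asks how much information shuffled noisy fragments can carry. There the fragments are chosen by a code and need not be random, and each one may be read several times.

Logarithms are natural, and $h$ is the binary entropy function. A codeword consists of $M$ *strands* $x_1,\dots,x_M\in\mathcal X^L$, with $\mathcal X$ finite. Limits are taken along any sequence with
$$M\to\infty,\qquad (\log M)/L\to r\in(0,\infty).$$
In the usual notation, $r=1/\beta$.

Strand $i$ is read $D_i$ times. Each read passes independently through a discrete memoryless channel (DMC) $W$, and the decoder receives all reads in uniformly random order. There are two standard sampling models:

- The $D_i$ are i.i.d. with a law $q$ of finite mean $\lambda$.
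- There are $\lfloor\lambda M\rfloor$ uniform draws with replacement. In this case $q$ denotes the Poisson($\lambda$) law.

A code with $J$ messages has rate $(\log J)/(ML)$. The capacity $C$ is the supremum of rates achievable with vanishing average error probability.

For $X\sim P$ and conditionally independent outputs $Y_1,Y_2,\dots$ of $W$, put
$$I_d=I_d(P)=I(X;Y_1,\dots,Y_d),\qquad C_d=\max_P I_d(P).$$
The known low-noise formula is
$$\max_P\sum_{d\ge1}q_d\,\bigl(I_d(P)-r\bigr).\tag{1}$$

The best previous results are the following; see [3] for a survey.

- Shomorony and Heckel [2] solved the noiseless case. They also proved (1) for the binary symmetric channel BSC($p$) when $D_i\le1$, $p<1/4$ and $2r<\log2-h(2p)$.
- Lenz, Siegel, Wachter-Zeh and Yaakobi [4], and Levick, Heckel and Shomorony [5], proved (1) for multiple reads under low-noise conditions.
- Weinberger and Merhav [6] gave a converse for general DMCs that matches (1) when $\beta$ exceeds a critical value. They also state that (1) is achievable for every $\beta>1$ and every DMC.
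- Goyal, Pearson, Ribeiro and Kas Hanna [7] obtained the analogue of (1) for BSC synthesis noise followed by BSC sequencing noise, again at low noise.
- Liu and Raviv [8] recently solved the BSC with exactly one read per strand, for all parameters. They also solved the BSC torn paper channel, proving a conjecture of [9]. They leave open other channels, insertions and deletions, lost fragments, and multiple reads.
- The shotgun sequencing capacity is known without noise [10]. With erasures there are bounds that do not match [11, 12].

## 2. Results

### 2.1 The standard channel

**Theorem 1.** For every DMC $W$, every $r>0$ and either sampling model,
$$\boxed{\,C=\max_P\sum_{d\ge1}q_d\,\Bigl[\min\bigl\{\,I_d(P)-r,\ \ d\,(I_1(P)-r)\,\bigr\}\Bigr]^+\,}\tag{2}$$
At rates above $C$, the error probability of any sequence of codes tends to one.

The two terms have a simple interpretation. Either the $d$ reads of a strand act together and pay for one index, or they act separately and pay for $d$ indices. For $d\ge2$, the first term is the minimum exactly when
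$$r\le\theta_d:=\frac{dI_1-I_d}{d-1}.$$
The sequence $\theta_d$ is nondecreasing. It starts at $\theta_2=I(Y_1;Y_2)$ and tends to $I_1$.

For example, take BSC($p$) with Poisson sampling. The uniform input is optimal. When (1) is positive, it is the capacity if and only if $r\le\log 2-h(2p(1-p))$.

If $q_0<1$, Theorem 1 also shows that **$C>0$ if and only if $C_1>r$**. So the unrestricted achievability statement of [6] cannot hold. For BSC(0.1) and $\beta=2$ we have $C_1\approx0.368<r=0.5$, so $C=0$ at every coverage depth. Yet (1) tends to $\log2-0.5>0$ as $\lambda\to\infty$.

Because this contradicts a published result, we give a separate short proof of a stronger statement.

**Proposition 2.** Suppose $C_1<r$. There is $\gamma>0$ such that, for large $M$, the output of $N\le M^{1+\gamma}$ uniform draws has mutual information at most $M^{1-\gamma}$ with the codeword. This holds for every input distribution.

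### 2.2 Correlated reads

Theorem 1 is a special case of a more general theorem. Let $\Omega$ be a countable set of *states*. A state $\omega$ specifies a number $d(\omega)\ge0$ and an arbitrary DMC $W_\omega:\mathcal X\to\mathcal Y^{d(\omega)}$, with $\mathcal Y$ finite.

Strand $i$ has a hidden state $S_i$. It passes through $L$ uses of $W_{S_i}$ and produces $d(S_i)$ reads in $\mathcal Y^L$. Given the states, the noise on different strands is independent. All $N=\sum_i d(S_i)$ reads are output in uniformly random order. We assume:

**(S)** The vector $(S_1,\dots,S_M)$ is exchangeable and independent of the message. For some probability law $q$ on $\Omega$, $\Pr(S_1=\omega,S_2=\omega')\to q_\omega q_{\omega'}$. Also, $\mathbb EN=O(M)$.

Both sampling models above satisfy (S). So does the synthesis–sequencing channel of [7] with finite mean coverage.

Write $\pi\vdash G$ when $\pi$ is a partition of the set $G$. For a channel $W:\mathcal X\to\mathcal Y^d$ with input $X\sim P$, let $Y_B=(Y_a)_{a\in B}$ and define
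$$\varphi(P,W)=\max_{G\subseteq[d]}\Bigl\{\min_{\pi\vdash G}\sum_{B\in\pi}\bigl(H(Y_B)-r\bigr)-H(Y_G\mid X)\Bigr\}.\tag{3}$$
The empty set $G$ contributes $0$. The one-block partition shows that $0\le\varphi\le\log|\mathcal X|$. The function $\varphi$ is continuous in $P$.

**Theorem 3.** Under (S), the capacity is
$$C=\max_P\sum_\omega q_\omega\,\varphi(P,W_\omega),$$
and the strong converse holds.

Sections 6 and 7 apply Theorem 3 to insertions and deletions (Theorem 4), and to torn paper and shotgun sequencing (Theorem 5).

**Method and credit.** The obstacle in the converse, identified in [2], is that a codeword may contain many similar strands. We describe a small sample of the strands, at negligible cost. A group of reads is then either explained by the sample, in which case it carries no information, or explained by its own strand, in which case it pays for an index.

Approximating an output law by a sample is the idea of channel resolvability [13]. Converses that use an auxiliary output law are classical; see [14]. The minimum in (3) is a Dilworth truncation, which also governs the info-clustering of Chan et al. [15].

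## 3. Shuffled arrays

Let $Z$ be an $m\times d$ array with entries in a countable set. Its *shuffle* $\tilde Z$ is obtained by permuting each column independently and uniformly. The case $d=2$ with i.i.d. rows is the observation model of [1].

Write $Z_i$ for row $i$, and $Z_{i,B}$ for its restriction to the columns in $B$. For $u\in[m]^d$, put $Z[u]=(Z_{u_a,a})_{a\in[d]}$. If the column permutations are $\sigma=(\sigma_1,\dots,\sigma_d)$, put $U_i=(\sigma_1(i),\dots,\sigma_d(i))$. Then $\tilde Z[U_i]=Z_i$.

The first lemma bounds the likelihood of a shuffled array by a product over its true rows.

**Lemma A.** Let the rows $Z_i\sim\mu_i$ be independent, with marginals $\mu_{i,B}$. Let $p$ be the law of $\tilde Z$, and set
$$\Lambda_B=\sum_{i=1}^m\mu_{i,B},\qquad \Gamma(z)=\sum_{\pi\vdash[d]}\prod_{B\in\pi}\Lambda_B(z_B).$$
Then
$$\mathbb E\Bigl[\log\bigl((m!)^d\,p(\tilde Z)\bigr)-\sum_i\log\Gamma(Z_i)\Bigr]^+\le m+1.$$

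*Proof.* Note that $\Gamma\ge\mu_i$. Let $w_i=\mu_i/\Gamma$, with $0/0=0$, and let
$$T_i=T_i(\tilde Z)=\sum_{u\in[m]^d}w_i(\tilde Z[u]).$$
This sum is positive almost surely, and shuffling does not change it.

Suppose the level sets of $u$ form the partition $\pi$, and $u$ takes the value $i_B$ on $B$. Independence of the rows gives $\Pr(Z[u]=z)=\prod_{B\in\pi}\mu_{i_B,B}(z_B)$. Hence $\sum_u\Pr(Z[u]=z)\le\Gamma(z)$, and so $\mathbb ET_i\le1$.

Now put
$$\Xi=\frac{(m!)^d\,p(\tilde Z)}{\prod_i\Gamma(Z_i)\,T_i}.$$
The joint law of $(\sigma,\tilde Z)$ is $(m!)^{-d}\prod_i\mu_i(\tilde z[U_i])$. Therefore
$$\mathbb E\,\Xi=\sum_{\tilde z:\,p(\tilde z)>0}p(\tilde z)\sum_\sigma\prod_i\frac{w_i(\tilde z[U_i])}{T_i(\tilde z)}\le1.$$
The inequality holds because the inner sum equals $1$ when it is extended to all $(U_1,\dots,U_m)\in([m]^d)^m$.

The bracket in the statement equals $\log\Xi+\sum_i\log T_i$. Its positive part is at most $\Xi+\sum_iT_i$. ∎

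The second lemma constructs one auxiliary law that allows a free choice of partition in each row.

**Lemma B.** For each nonempty $B\subseteq[d]$, let $\rho_B$ be a probability law on $B$-tuples. There is a probability law $R$ on arrays, invariant under permutations within columns, such that for every array $z$ and all $\pi_1,\dots,\pi_m\vdash[d]$,
$$(m!)^d\,R(z)\ge e^{-K_dm}\prod_{i=1}^m\prod_{B\in\pi_i}m\,\rho_B(z_{i,B}).$$
The constant $K_d$ depends only on $d$.

*Proof.* Let $b_d$ be the number of partitions of $[d]$. Choose a uniform partition independently for each row. Fill each block $B$ with an independent sample from $\rho_B$, and then shuffle. Let $R$ be the resulting law.

Fix $\pi_1,\dots,\pi_m$, and let $E_B=\{i:B\in\pi_i\}$. For each column $a$, the sets $E_B$ with $B\ni a$ partition $[m]$. Choose a permutation of each $E_B$ and apply it in every column $a\in B$. This gives $\prod_B|E_B|!$ distinct shuffles, and each preserves $\prod_i\prod_{B\in\pi_i}\rho_B(z_{i,B})$. Hence
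$$R(z)\ge b_d^{-m}(m!)^{-d}\prod_B|E_B|!\ \prod_i\prod_{B\in\pi_i}\rho_B(z_{i,B}).$$
Since $n!\ge m^ne^{-m}$ for all $n\ge0$, we may take $K_d=\log b_d+2^d$. ∎

The third lemma compares a mixture with a small sample of its components, supplemented by the component that produced the observation.

**Lemma C.** Let $\nu_1,\dots,\nu_m$ be probability laws with average $\bar\nu$. Let $j_0,\dots,j_k$ be independent and uniform on $[m]$. Put $\hat\nu=\frac1k\sum_{t=1}^k\nu_{j_t}$, and draw $V\sim\nu_{j_0}$. Then
$$\mathbb E\,\frac{\bar\nu(V)}{\hat\nu(V)+\nu_{j_0}(V)/k}\le1.$$

*Proof.* With $0/0=0$, the expectation equals
$$k\sum_v\bar\nu(v)\,\mathbb E\,\frac{\nu_{j_0}(v)}{\sum_{t=0}^k\nu_{j_t}(v)}.$$
By symmetry in $j_0,\dots,j_k$, the inner expectation is at most $1/(k+1)$. ∎

## 4. Proof of Theorem 3

### 4.1 A single state

Fix $W:\mathcal X\to\mathcal Y^d$, with marginal channels $W_B$. Write $PW_B$ for the output law of $W_B$ under input $P$. Send $m$ strands through $W^L$, where $1\le m\le M$. Their reads form an array $Z$ with one row per strand. Let $p_x$ be the law of $\tilde Z$ on input $x=(x_1,\dots,x_m)$.

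Write $F\lesssim F'$ if $\mathbb E(F-F')^+=o(ML)$, uniformly in $m$ and in the input. This relation is transitive, and finitely many such relations may be added.

We use two estimates. First,
$$m\,|\log m-rL|\le m\log(M/m)+M\,|\log M-rL|=o(ML).\tag{4}$$
Second, suppose $x_i$ has type (empirical distribution) $P$, or is drawn from $P^L$. With entropies evaluated at input $P$,
$$\begin{aligned}\mathbb E\,\bigl|\log W_B^L(Z_{i,B}\mid x_i)+L\,H(Y_B\mid X)\bigr|&=O(\sqrt L),\\ \mathbb E\,\bigl|\log (PW_B)^L(Z_{i,B})+L\,H(Y_B)\bigr|&=O(\sqrt L).\end{aligned}\tag{5}$$

Indeed, each logarithm is a sum of $L$ independent terms, and each expression is centered. The variance is at most $L\sup_Q\sum_yQ(y)\log^2Q(y)$, where $Q$ ranges over the output laws of $W_B$. This supremum is finite, so (5) is uniform in $P$.

We can sum (5) over all the subsets $B$. It therefore applies even when the subsets are chosen after seeing $Z$.

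**Lemma D (upper bound).** There is a probability law $R$, not depending on $x$, such that for every input $x$ with strand types $P_1,\dots,P_m$,
$$\log\frac{p_x(\tilde Z)}{R(\tilde Z)}\lesssim L\sum_i\varphi(P_i,W).$$

*Proof.* **The auxiliary law.** Let $k=\lceil m/L\rceil$. Let $\mathcal T$ be the set of types of length $L$, so $\log|\mathcal T|=O(\log L)$. For a list $s=(s_1,\dots,s_k)$ of words in $\mathcal X^L$, put
$$\nu_{s,B}=\frac1k\sum_{t=1}^kW_B^L(\cdot\mid s_t),\qquad \rho_{s,B}=\frac{\nu_{s,B}+\sum_{P\in\mathcal T}(PW_B)^L}{1+|\mathcal T|}.$$
Let $R_s$ be the law that Lemma B builds from the $\rho_{s,B}$. Let $R$ be the average of $R_s$ over all lists $s$. There are $|\mathcal X|^{kL}=e^{O(M)}$ lists, so $R\ge e^{-O(M)}R_s$ for every $s$.

**Choosing the sample.** Fix $x$. Let $\mu_i=W^L(\cdot\mid x_i)$, and use the notation of Lemma A. Put
$$\xi_{i,B}=\frac{\Lambda_B(Z_{i,B})}{m\,\nu_{s,B}(Z_{i,B})+(m/k)\,\mu_{i,B}(Z_{i,B})}.$$
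If $s$ consists of $k$ independent uniform samples from the strands of $x$, Lemma C gives $\mathbb E\sum_{i,B}\xi_{i,B}\le2^dm$. Fix one list $s$ for which this bound holds, with the expectation now over $Z$ alone. Since $m/k\le L$,
$$\log\Lambda_B(Z_{i,B})\le\log\max\bigl\{m\,\nu_{s,B}(Z_{i,B}),\ \mu_{i,B}(Z_{i,B})\bigr\}+\log(2L)+\xi_{i,B}.\tag{6}$$

**The numerator.** Let $\pi_i$ be a partition giving the largest term of $\Gamma(Z_i)$. Call a block $B\in\pi_i$ *common* if $m\,\nu_{s,B}(Z_{i,B})\ge\mu_{i,B}(Z_{i,B})$, and *private* otherwise. Lemma A and (6) give
$$\log\bigl((m!)^dp_x(\tilde Z)\bigr)\lesssim\sum_i\Bigl[\sum_{B\text{ common}}\log\bigl(m\,\nu_{s,B}(Z_{i,B})\bigr)+\sum_{B\text{ private}}\log\mu_{i,B}(Z_{i,B})\Bigr].\tag{7}$$

**The denominator.** Let $G_i$ be the union of the private blocks of row $i$. Let $\tau_i\vdash G_i$ minimize $\sum_{B\in\tau_i}(H(Y_B)-r)$ at input $P_i$. In row $i$, apply Lemma B to the partition formed by the common blocks together with $\tau_i$. Since $R(\tilde Z)=R(Z)$,
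$$\begin{aligned}\log\bigl((m!)^dR(\tilde Z)\bigr)\ge{}&\sum_i\Bigl[\sum_{B\text{ common}}\log\bigl(m\,\nu_{s,B}(Z_{i,B})\bigr)+\sum_{B\in\tau_i}\log\bigl(m\,(P_iW_B)^L(Z_{i,B})\bigr)\Bigr]\\&-O(M\log L).\end{aligned}\tag{8}$$

Subtract (8) from (7). The common blocks cancel. By (4) and (5),
$$\log\frac{p_x(\tilde Z)}{R(\tilde Z)}\lesssim L\sum_i\Bigl[\sum_{B\in\tau_i}\bigl(H(Y_B)-r\bigr)-\sum_{B\text{ private}}H(Y_B\mid X)\Bigr],$$
where the entropies in term $i$ are evaluated at $P_i$. The last inner sum is at least $H(Y_{G_i}\mid X)$, by subadditivity of entropy. So the bracket is at most $\varphi(P_i,W)$. ∎

**Lemma E (lower bound).** Draw the input $\mathbf X$ with all symbols i.i.d. from $P$, and let $p$ be the unconditional law of $\tilde Z$. Then
$$mL\Bigl[\min_{\pi\vdash[d]}\sum_{B\in\pi}\bigl(H(Y_B)-r\bigr)-H(Y_{[d]}\mid X)\Bigr]\lesssim\log\frac{p_{\mathbf X}(\tilde Z)}{p(\tilde Z)}.$$

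*Proof.* Keeping only the true shuffle gives
$$(m!)^d\,p_{\mathbf X}(\tilde Z)\ge\prod_iW^L(Z_i\mid \mathbf X_i).$$
Unconditionally, the rows are i.i.d. with law $(PW)^L$. Lemma A therefore applies with $\Lambda_B=m(PW_B)^L$, and gives
$$\log\bigl((m!)^dp(\tilde Z)\bigr)\lesssim\sum_i\max_{\pi\vdash[d]}\sum_{B\in\pi}\log\bigl(m\,(PW_B)^L(Z_{i,B})\bigr).$$
Combine the two bounds and apply (4) and (5). ∎

### 4.2 Removing side information

**Lemma F.** Suppose a channel outputs $(Y,A)$. Suppose that, for every input, $A$ lies in a fixed set of size $K$ with probability at least $1-\delta$. If some code has $J$ messages and error probability $\eta$, then for every $J'$ there is a code with $J'$ messages that is decoded from $Y$ alone with error probability at most $\eta+\delta+KJ'/J$.

*Proof.* Run the original decoder on all $K$ values of $A$. The resulting list contains the transmitted message with probability at least $1-\eta-\delta$.

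Form a new code by drawing $J'$ of the original messages independently and uniformly. Decode to the unique draw that lies in the list. Each draw that was not transmitted is independent of the list, so it lies in the list with probability at most $K/J$. A union bound and averaging finish the proof. ∎

Say that $A$ has *rate at most $\varepsilon$* if we can take $\delta\to0$ and $\log K$ at most $\varepsilon+o(1)$ times the number of input symbols. By Lemma F, such side information increases capacity by at most $\varepsilon$.

### 4.3 Combining the states

By (S) and Scheffé's lemma, the law of $(S_1,S_2)$ converges to $q\otimes q$ in total variation. Expanding the second moment and using exchangeability gives
$$\frac1M\sum_i\bigl(g_i(S_i)-\mathbb E_q\,g_i\bigr)\to0\quad\text{in }L^2,\tag{9}$$
uniformly over all functions $g_i:\Omega\to[0,\log|\mathcal X|]$.

Let $C^*$ be the formula in Theorem 3. Fix $\eta>0$ and a finite set $\Omega_0$ with $q(\Omega\setminus\Omega_0)\log|\mathcal X|\le\eta$.

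**Converse.** Give the decoder the following, from which it can simulate the true output:

- all the states;
- for each $\omega\in\Omega_0$, the shuffled array of reads from the strands in state $\omega$;
- every strand whose state lies outside $\Omega_0$, without noise.

Given the states and the input, the arrays are independent. Define an auxiliary output law $R$ as follows. Use the true law for the states. Given the states, use the product of the laws from Lemma D for the nonempty arrays and the uniform law for the revealed strands.

Let $p_x$ now denote the law of this whole output. Put $g_i(\omega)=\varphi(P_i,W_\omega)$ for $\omega\in\Omega_0$, and $g_i(\omega)=\log|\mathcal X|$ otherwise. Lemma D gives
$$\log(p_x/R)\lesssim L\sum_ig_i(S_i).$$
Also $\mathbb E_q\,g_i\le C^*+\eta$ for every $i$. Put $a=ML(C^*+2\eta)$. By (9) and Markov's inequality,
$$\max_x\Pr\bigl(\log(p_x/R)>a\bigr)\to0.$$

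The decoding sets of a code are disjoint, so their $R$-measures sum to at most one. A code with $J$ messages therefore succeeds with probability at most
$$\max_x\Pr\bigl(\log(p_x/R)>a\bigr)+e^a/J.$$
This tends to zero at every rate above $C^*+2\eta$.

**Achievability.** Let $P$ attain $C^*$. For each $\omega\in\Omega_0$, let $G_\omega$ attain the maximum in (3).

Tell the decoder the states, with all states outside $\Omega_0$ replaced by a single symbol. Also give each read a label. The label is $(\omega,j)$ if the read is component $j\in G_\omega$ of a strand in state $\omega\in\Omega_0$. Otherwise the label is "discard".

There are finitely many labels, and $N\le M\sqrt L$ with probability tending to one. So this side information has rate zero.

For each $\omega\in\Omega_0$, the labelled reads, in order of appearance, form a shuffled array with columns $G_\omega$. Use the i.i.d. input $P$. Given the revealed states, the arrays are independent, both with and without conditioning on the input. So the information density $\imath$ between the input and this output is the sum of the information densities of the arrays.

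Apply Lemma E to each channel $W_\omega$ restricted to $G_\omega$. Together with (9), it gives $\Pr(\imath\le a')\to0$ for $a'=ML(C^*-2\eta)$.

Shannon's random coding bound (see [14]) provides a code with $J$ messages and error probability at most $\Pr(\imath\le a')+Je^{-a'}$. Thus every rate below $C^*-2\eta$ is achievable with the side information, and Lemma F removes it. Letting $\eta\to0$ proves Theorem 3. ∎

**Remark (reads made of words).** Finiteness of $\mathcal Y$ was used only for (5) and for attainment of the maximum over $P$. So Theorem 3 also holds, with a supremum, when the letters of $\mathcal Y$ are finite words over a finite alphabet and their lengths have finite second moments.

To check (5), take a probability law $\varrho$ on $B$-tuples of words for which $\log(1/\varrho)$ is affine in the total length. Use $\log(1/Q)\le\log(1/\varrho)+\log^+(\varrho/Q)$ and $(\log^+t)^2\le t$. These give $\mathbb E_Q\log^2Q\le2\,\mathbb E_Q\log^2\varrho+2$, which is bounded uniformly over the output laws $Q$.

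## 5. Independent reads

**Proof of Theorem 1.** Take the state of a strand to be its number of reads. The reads are conditionally independent, so the expression in braces in (3) equals
$$\min_{\pi\vdash G}\sum_{B\in\pi}(I_{|B|}-r).$$

The sequence $I_d$, with $I_0=0$, is nondecreasing. It is also concave, because
$$I_{d+1}-I_d=H(Y_{d+1}\mid Y_1,\dots,Y_d)-H(Y_1\mid X)$$
is nonincreasing in $d$.

Let $g=|G|\ge2$. Concavity gives $I_j\ge I_1+\frac{j-1}{g-1}(I_g-I_1)$ for $1\le j\le g$. A partition with $k$ blocks therefore has value at least
$$k(I_1-r)+\frac{g-k}{g-1}(I_g-I_1).$$
This bound is affine in $k$, and it is exact for $k=1$ and $k=g$. So the minimum over partitions is
$$f_g=\min\{I_g-r,\ g(I_1-r)\},$$
which is also correct for $g=1$.

If $I_1\le r$, every $f_g$ is nonpositive. If $I_1>r$, then $f_g$ is positive and nondecreasing in $g$. In both cases $\varphi=f_d^+$, and Theorem 3 gives (2). ∎

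The stated properties of $\theta_d=I_1-(I_d-I_1)/(d-1)$ follow from concavity and boundedness of $I_d$. Since $\theta_d\le I_1$, we also have
$$f_d^+=d\,(I_1-r)^+-(d-1)(\theta_d-r)^+,\tag{10}$$
where the second term is absent for $d=1$.

**Proof of Proposition 2.** Of the results above, this proof uses only Lemma C.

Let $Q$ be the capacity-achieving output law of $W$, so that $D(W(\cdot\mid a)\Vert Q)\le C_1$ for every letter $a$. Choose $\tau>0$ with $C_1<(1-3\tau)r$. Rényi divergence tends to relative entropy as its order tends to one. So there is $t\in(0,1]$ such that, for large $M$, every strand $x_i$ and $V\sim W^L(\cdot\mid x_i)$,
$$\mathbb E\bigl(W^L(V\mid x_i)/Q^L(V)\bigr)^t\le M^{t(1-3\tau)}.$$

Use the notation of Lemma C with $m=M$, $\nu_i=W^L(\cdot\mid x_i)$ and $k=\lceil M^{1-\tau}\rceil$. Let $s$ be the list of the $k$ sampled strands. Put $\delta=M^{-\tau}$ and $R_s=(1-\delta)\hat\nu+\delta Q^L$.

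Given the codeword and $s$, the $N$ reads are i.i.d. with law $\bar\nu$. Hence
$$\begin{aligned}I(\text{codeword};\text{reads})&\le H(s)+I(\text{codeword};\text{reads}\mid s)\\&\le kL\log|\mathcal X|+N\,\mathbb E\,D(\bar\nu\Vert R_s).\end{aligned}$$
By Lemma C and Jensen's inequality,
$$\mathbb E\,D(\bar\nu\Vert R_s)\le\mathbb E\log\frac{\hat\nu(V)+\nu_{j_0}(V)/k}{R_s(V)}\le\mathbb E\log\Bigl(\frac1{1-\delta}+\frac{\nu_{j_0}(V)}{k\delta\,Q^L(V)}\Bigr).$$
Since $\log(1+u)\le u^t/t$ and $k\delta\ge M^{1-2\tau}$, this is at most $2\delta+M^{-t\tau}/t$.

The mutual information is therefore $O(M^{1-\tau}\log M+NM^{-t\tau})$. Take $\gamma=t\tau/3$. ∎

## 6. Insertions and deletions

Keep either sampling model of Section 1. Now let the read channel replace each symbol independently by a random word, possibly empty, and output the concatenation. The law of the word depends on the symbol. We assume that the words use a finite alphabet and that their lengths have finite second moments. This is Dobrushin's model [16] of insertions, deletions and substitutions.

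For a law $P$ on $\mathcal X^n$, put $I_d^{(n)}(P)=\frac1nI(X^n;Y_1,\dots,Y_d)$, where the $Y_j$ are independent reads of $X^n$. Let $F_n$ be (2) with $I_d$ replaced by $I^{(n)}_d$ and with a supremum over such $P$. Let $C_{\rm read}=\lim_n\sup_PI_1^{(n)}(P)$. This limit exists by subadditivity and is Dobrushin's capacity formula for the read channel.

**Theorem 4.** For every $n\ge2$,
$$F_n-O\!\left(\frac{\log n}{n}\right)\le C\le F_n.$$
If $q_0<1$, then $C>0$ exactly when $C_{\rm read}>r$. If every strand is read at most once, then
$$C=(1-q_0)(C_{\rm read}-r)^+.$$

*Proof.* Split each strand into $\lfloor L/n\rfloor$ blocks of length $n$ and a remainder. Consider the *marked* channel, which shows the block boundaries in each read and omits the output of the remainder.

The marked channel is memoryless over $\mathcal X^n$, with parameter $nr$. By the remark in Section 4 and the proof of Theorem 1, its capacity per original symbol is $F_n$.

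The true output is determined by the marked output together with the outputs of the remainders. Those outputs have expected total length $O(M)$, so they have rate zero. Lemma F gives $C\le F_n$.

Conversely, the marked output is determined by the true output together with the lengths of the block outputs. With probability tending to one, these are at most $K=\lceil(\lambda+1)ML/n\rceil$ nonnegative integers. By Chebyshev's inequality, their sum is at most $wML$ with probability tending to one, for an integer $w$ independent of $n$.

After padding with zeros, the number of such sequences is
$$\binom{K+wML}{K}\le\bigl(e(1+wn)\bigr)^K.$$
So the lengths have rate $O((\log n)/n)$, and Lemma F gives the lower bound.

Finally, $(I_1-r)^+\le f_d^+\le d(I_1-r)^+$. Letting $n\to\infty$ gives
$$(1-q_0)(C_{\rm read}-r)^+\le C\le\lambda\,(C_{\rm read}-r)^+,$$
which proves the remaining claims. ∎

## 7. Torn paper and shotgun sequencing

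Now the codeword is a single string of length $n$, and rates are per symbol. The reads are substrings. Each passes independently through a DMC $W$, and the reads are then shuffled. We consider two models, with constants $\alpha,c,\ell>0$.

- **Torn paper.** Each gap between symbols is cut independently with probability $\alpha/\log n$. Each fragment is read an independent number of times, with a law $q$ of finite mean.
- **Shotgun.** There are $\lfloor cn/(\ell\log n)\rfloor$ reads of length $\lfloor\ell\log n\rfloor$. Their starting points are independent and uniform, with the string taken cyclically.

Assume that one input law attains $C_d$ for every $d$ up to the largest possible number of reads of a symbol. This holds for erasure and modulo-additive channels, by symmetry and concavity of mutual information. For torn paper with at most one read per fragment, it holds for **every** DMC. Evaluate $\theta_d$ at this input law.

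For $T>0$, define a random multiset $\Pi_T$ of subintervals of $[0,T]$.

- For torn paper, take the intervals between consecutive points of a Poisson process of rate $\alpha$. Repeat each one independently according to $q$.
- For shotgun, take the intervals $[t,t+\ell]$, where $t$ runs over a Poisson process of rate $c/\ell$ on $[0,T-\ell]$.

Let $n_B(t)$ be the number of intervals in $B$ that contain $t$. With $C_0=0$, put
$$\Psi_T=\frac1T\,\mathbb E\max_{G\subseteq\Pi_T}\ \min_{\pi\vdash G}\ \sum_{B\in\pi}\Bigl(\int_0^TC_{n_B(t)}\,dt-1\Bigr).\tag{11}$$

**Theorem 5.** In both models, $C=\Psi_T+O(1/T)$. The shotgun capacity is positive exactly when $\ell C_1>1$. The torn paper capacity is
$$C=\sum_{d\ge1}q_d\Bigl[d\,C_1e^{-\alpha/C_1}-(d-1)\,\theta_d\,e^{-\alpha/\theta_d}\Bigr].$$
Here $\theta e^{-\alpha/\theta}$ means $0$ at $\theta=0$, and the second term is absent for $d=1$.

For the BSC with $q_1=1$, this recovers the formula $C_1e^{-\alpha/C_1}$ of [8].

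*Proof.* **A trimmed channel.** Fix $T$ and an integer $k$. Put $\varepsilon=T/k$ and $b=\lfloor\varepsilon\log n\rfloor$. Divide the string into $M=\lfloor n/(kb)\rfloor$ strands and a remainder. Each strand consists of $k$ *cells* of length $b$.

Keep only the reads that lie inside a strand and avoid its first and last symbols. Trim each kept read to the whole cells it contains, and drop it if there are none.

View a strand as a word of length $b$ over $\mathcal X^k$, whose $t$-th letter collects the $t$-th symbols of the cells. Likewise, view a trimmed read of $j$ cells as a word of length $b$ over $\mathcal Y^j$. Let the state of a strand be the multiset of cell ranges of its trimmed reads.

For torn paper, the states are i.i.d. and converge in law. For shotgun, they are multinomial counts that converge to independent Poisson counts. So (S) holds, and the limiting state is $\Pi_T$ trimmed to the grid of mesh $\varepsilon$. Theorem 3 applies with $L=b$ and $r=1/\varepsilon$.

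The reads are conditionally independent, so (3) depends only on the quantities $I(X;Y_B)$ and is nondecreasing in each. By memorylessness, $I(X;Y_B)\le\sum_{\text{cells}}C_{n_B(\text{cell})}$. The product of the common optimal input law gives equality for all $B$ at once.

Hence the capacity $C'$ of the trimmed channel, per original symbol, is (11) with trimmed intervals. Since $0\le C_{d+1}-C_d\le C_1$, trimming one interval changes each sum in (11) by at most $2\varepsilon C_1$. Thus $C'=\Psi_T+O(\varepsilon)$. Here and below, the constants do not depend on $T$ or $k$.

**Comparison with the true channel.** The instructions for trimming or dropping a read take $O(\log\log n)$ nats. The expected number of reads is $O(n/\log n)$. So the instructions have rate zero, and Lemma F gives $C\ge C'$.

For the other direction, count the removed symbols. Trimming removes fewer than $2b$ symbols per read. The reads covering any given symbol have expected total length $O(\log n)$. Apply this to the $2M$ strand ends and to the remainder. The expected number of removed symbols is then $O(n(\varepsilon+1/T))$.

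By Markov's inequality, with probability at least $1/2$ at most twice this number are removed. The true output can be rebuilt from the trimmed output, the removed symbols, the instructions, and the lengths of the dropped reads. Apart from an event of probability $o(1)$, those lengths are then $o(n)$ integers with sum $O(n)$, so they cost $o(n)$ nats.

Apply Lemma F with $\delta=1/2+o(1)$. It turns reliable codes for the true channel into codes for the trimmed channel with error probability at most $1/2+o(1)$. The loss in rate is $O(\varepsilon+1/T)$. The strong converse in Theorem 3 then gives $C\le C'+O(\varepsilon+1/T)$. Letting $k\to\infty$ proves $C=\Psi_T+O(1/T)$.

**Evaluation.** Consider shotgun sequencing. If $\ell C_1\le1$, the partition into singletons shows that $\Psi_T=0$. If $\ell C_1>1$, take $G$ to be the set of intervals that meet no other interval. These have positive density, and each contributes at least $\ell C_1-1$. So $C>0$.

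For torn paper, splitting a block of a partition by fragment preserves the total integral and cannot increase the sum in (11). The max–min is therefore additive over fragments. By (10) with $r=1/u$, a fragment of length $u$ that is read $d$ times contributes
$$d\,(uC_1-1)^+-(d-1)(u\theta_d-1)^+.$$
The expected number of fragments with length in $du$ is $(T-u)\alpha^2e^{-\alpha u}\,du$. Let $T\to\infty$ and use
$$\int_0^\infty\alpha^2e^{-\alpha u}(u\theta-1)^+\,du=\theta e^{-\alpha/\theta}.$$
This gives the stated formula. ∎

**Scope.** The codes in this paper are random, and no efficient decoder is claimed. The insertion–deletion and shotgun capacities are given as limits with convergence rates, not in closed form.
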